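# Soliton resolution in the high-energy regime of FPU-type chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study FPU-type chains whose potential has an algebraic hard core, such as the Lennard-Jones chain. We prove that there is a speed $c_*$, depending only on the potential, such that every finite-energy solution converges in the region $|k|\ge c_*t$ to a finite sum of separating solitary waves. No smallness, localization, symmetry or genericity is assumed. The key step is a monotonicity principle: a fast front that runs into a nearly quiescent chain turns into a solitary wave, however much energy follows behind it.

*Keywords:* soliton resolution, lattice waves, high-energy regime of FPU-type chains, relative energy

## 1 Introduction

Solitary waves matter in nonlinear lattices because general solutions are expected to break up into such waves and a slower remainder. For the Fermi-Pasta-Ulam or FPU-type chain, this *soliton resolution* problem concerns the system

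$$\dot r_k=v_k-v_{k+1},\qquad \dot v_k=f(r_{k-1})-f(r_k),\qquad k\in\mathbb Z .\tag{1}$$

Here $v_k$ is the velocity of particle $k$, $r_k$ is the compression of the bond between the particles $k$ and $k+1$, and $f=\Phi'$ is the derivative of the interaction potential. We write $u_k=(r_k,v_k)$ and $e(u_k)=\frac12v_k^2+\Phi(r_k)$.

Solitary waves exist for a large class of potentials [7, 9], and their stability has been established in two regimes. Friesecke and Pego [6] treat near-sonic waves, with extensions by Mizumachi to the energy space [16] and to sums of small waves [17]. Waves of high energy approach those of the hard-sphere model [5, 18]. Herrmann and Matthies derived precise asymptotic formulas for them [10] and later proved their local uniqueness [11] and asymptotic stability [12]. All these stability theorems assume that the initial data are already close to the waves in question.

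For large data, soliton resolution is known for integrable systems such as the Toda chain [14] and the Benjamin-Ono equation [8], and for some non-integrable wave equations with radial symmetry [3, 13]. In this paper we prove it, outside a fixed cone, for all finite-energy solutions of chains with a hard core.

### 1.1 Chains with a hard core

**Assumption 1 (interaction potential).** *The potential $\Phi\in C^3((-\infty,1))$ satisfies $\Phi(0)=\Phi'(0)=0$, $\Phi''(0)=1$, and the following conditions.*

1. *For some $m>0$, the function $(1-r)^{m+3}\Phi'''(r)$ lies between two positive constants on $[0,1)$.*
2. *For $r<0$ we have $\Phi(r)>0$ and $\Phi'(r)>r$. Moreover, $\Phi'$ and $\Phi''$ are bounded on $(-\infty,0]$, and $\liminf_{r\to-\infty}\Phi(r)>0$.*

Direct differentiation shows that this covers

$$\Phi(r)=\frac{(1-r)^{-m}-mr-1}{m(m+1)}\qquad\text{and}\qquad \Phi(r)=\frac{\big((1-r)^{-n}-1\big)^2}{2n^2}$$

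for all $m,n>0$. The first is the potential of [10], where $m>1$ is required. The second is the Lennard-Jones potential, with $m=2n$ and classically $n=6$.

A *finite-energy solution* is a solution of (1) with $u(0)\in\ell^2(\mathbb Z;\mathbb R^2)$ and $r_k(0)<1$ for all $k$. The conserved energy $E=\sum_ke(u_k)$ confines all $r_k$ to a half-line $(-\infty,r_{\max}]$ with $r_{\max}<1$. Since $f$ is Lipschitz there, the solution is global.

We describe solitary waves by the motion of a single bond in time. Suppose that

$$R(t)=\int_{\mathbb R}(T-|t-s|)_+\,f(R(s))\,ds,\qquad V(t)=\int_t^{t+T}f(R(s))\,ds ,\tag{2}$$

and define the lattice state $U[x]$ by $U[x]_k=(R,V)\big(T(x-k)\big)$. Then $t\mapsto U[x_0+ct]$ solves (1) with speed $c=1/T$.

**Theorem 2 (family of high-energy waves).** *There exist $\alpha_*<1$ and a continuous family $U_\alpha$, $\alpha_*\le\alpha<1$, of exponentially localized solitary waves. The profile $R_\alpha$ is even, nonnegative and unimodal, with $R_\alpha(0)=\alpha$. The energy $H(\alpha)$ is strictly increasing. As $\alpha\to1$ we have $H(\alpha)=2\Phi(\alpha)+O(1)$ and $c(\alpha)^2=(4+o(1))\Phi(\alpha)$.*

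For closely related potentials this is essentially contained in [5, 10, 12, 18]. We give a short proof in §2 because we need additional estimates for the tails.

### 1.2 Statement of the resolution result

We write $\|u\|_{k\ge x}$ for the $\ell^2$-norm over the sites $k\ge x$, and similarly for other sets of sites.

**Theorem 3 (soliton resolution outside a fixed cone).** *There is a constant $c_*$, depending only on $\Phi$, with the following property. For every finite-energy solution $u$ there exist an integer $N\ge0$, amplitudes $\alpha_1,\dots,\alpha_N$ with $c(\alpha_1)\ge\dots\ge c(\alpha_N)\ge c_*$, and Lipschitz functions $x_1,\dots,x_N$ such that*

$$\Big\|u(t)-\sum_{i=1}^NU_{\alpha_i}[x_i(t)]\Big\|_{k\ge c_*t}\to0,\qquad \dot x_i(t)\to c(\alpha_i),\qquad x_i(t)-x_{i+1}(t)\to\infty$$

*as $t\to\infty$.*

The symmetry $(r_k,v_k)\mapsto(r_{-k-1},-v_{-k})$ gives the same statement for $k\le-c_*t$. The speed $c_*$ does not depend on the energy, so the theorem allows arbitrarily many waves with arbitrarily large speed ratios. We do not show that $c_*$ can be lowered to the sound speed $1$, and we make no claim about the motion inside the cone.

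The next result gives a simple condition under which a wave is produced.

**Theorem 4 (a strong impact creates a solitary wave).** *There are constants $\lambda_*$ and $C$, depending only on $\Phi$, such that the following holds. Suppose that a finite-energy solution satisfies*

$$v_1(0)=\lambda\ge\lambda_*,\quad r_1(0)\le\tfrac14,\quad \|u(0)\|_{k\ge2}^2\le1/\lambda,\quad r_k(0),\,v_k(0)\ge-1\ \text{ for } k\le1 .$$

*Then $N\ge1$ and $H(\alpha_1)\ge\frac12\lambda^2-C\sqrt\lambda$.*

The compressions and forward velocities behind particle $1$ may be arbitrarily large. If a single particle in a resting chain is kicked, then all of the energy up to $O(E^{1/4})$ ends up in one solitary wave.

**Corollary 5 (rigidity of fast coherent structures).** *Let $u\neq0$ be a finite-energy solution with $u_{k+p}(t+\tau)=u_k(t)$ for some $p\in\mathbb N$ and $\tau>0$ with $p/\tau>c_*$. Then $u(t)=U_\alpha[x_0+c(\alpha)t]$ for some $\alpha$ and $x_0$.*

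Thus there are no fast traveling breathers and no fast bound states of several pulses. In particular, all constructions of solitary waves yield the same family at high speed, a question raised in [10, §1.4].

The proof removes one wave at a time, starting from the right. It rests on three observations.

1. The chain behind a front can push hard, but it can pull only with bounded force. A fast leading particle therefore passes almost all of its velocity on to its neighbor.
2. Particles cannot cross. This bounds the state $n$ sites behind the front by a power of $n$, independently of $E$.
3. The rear half of a solitary wave is a rarefaction, so the relative energy behind the wave has a favorable production term. This term dominates the losses at the front.

Relative energies and their sign along rarefactions come from the theory of conservation laws [1, 2]. The weighted energy estimates ahead of the front follow ideas of Martel and Merle [15] and Mizumachi [16]. Lemma 7 is a version of the Gronwall argument for the tip scaling in [10]. We use no spectral theory and none of the stability theorems above.

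The rest of this section contains two elementary estimates. We construct the waves in §2, define the front of a general solution in §3, and prove in §4 that a fast front becomes a solitary wave. The three results above are deduced in §5.

### 1.3 Preliminaries

The constants denoted by $C$ or implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\Phi$. Constants denoted by $M$ may depend on the solution. For $0\le r<1$ and $d=1-r$, Assumption 1 gives

$$1\le f'(r)\asymp d^{-m-2},\qquad f(r)\asymp r\,d^{-m-1},\qquad \Phi(r)\asymp r^2d^{-m}.$$

For all $r<1$ we have $f(r)\ge-C$ and $\Phi(r)\gtrsim\min\{r^2,1\}$.

**Lemma 6 (convexity defect).** *Let $0\le R<1$, $r<1$, $d=1-R$ and $\rho=r-R$. Then*

$$\Gamma(r,R):=f(r)-f(R)-f'(R)\rho\ \gtrsim\ d^{-m-1}\min\{\rho^2/d^2,\ |\rho|/d\}.\tag{3}$$

*If $r$ and $R$ are continuous functions on a compact interval, then $\Pi:=\int|f(r)-f(R)|\,dt$ satisfies*

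$$\Pi^2\lesssim\Big(\Pi+\int(1-R)^{-m-1}dt\Big)\int\Gamma(r,R)\,dt.\tag{4}$$

*Proof.* For $r\ge0$ we restrict the integral $\Gamma=\int_R^rf''(s)(r-s)\,ds$ to $|s-R|\le\frac12\min\{|\rho|,d\}$ and obtain (3). For $r<0$ we write

$$\Gamma(r,R)=(f(r)-r)+\Gamma(0,R)+(f'(R)-1)|r| .$$

Assumption 1 implies $f(r)-r\gtrsim\min\{r^2,|r|\}$. The first two terms give (3) for $R\le\frac12$, and the last two give it for $R>\frac12$.

By (3) we have $|f(r)-f(R)|\lesssim\Gamma+(d^{-m-1}\Gamma)^{1/2}$. Integration and the inequalities of Cauchy-Schwarz and Young yield (4). ∎

**Lemma 7 (perturbations of a collision).** *Let $c^2\asymp\delta^{-m}$. Suppose that $\ddot\rho=-2q\rho+b$ on an interval containing $0$, with $\dot\rho(0)=0$ and $0\le q(t)\le B(\delta+c|t|)^{-m-2}$. Then*

$$\sup|\dot\rho|+\int q|\rho|\,dt\le C_B\Big(\frac c\delta|\rho(0)|+\int|b|\,dt\Big).$$

*Proof.* We have $|\rho(t)|\le|\rho(0)|+|t|\sup_{[0,t]}|\dot\rho|$, as well as $\int q\,dt\lesssim Bc/\delta$ and $\int|t|\,q\,dt\lesssim B$. Now integrate the equation and apply Gronwall's lemma. ∎

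## 2 The family of high-energy waves

For a solution of (2) with $R(0)=\alpha$ we write

$$\delta=1-\alpha,\qquad c=1/T,\qquad \varepsilon=T^2,\qquad F=f(R),\qquad\omega=-\dot R .$$

In this section $\alpha$ is close to $1$, and $o(1)$ refers to $\alpha\to1$.

### 2.1 Existence and tail estimates

**Lemma 8 (shape of the waves).** *Equation (2) has an even, nonnegative, unimodal solution with $R(0)=\alpha$ and the following properties.*

- *(a) $c^2=(4+o(1))\Phi(\alpha)\asymp\delta^{-m}$, $\ \int F\,dt=(1+o(1))c$, and $1-R(t)\asymp\delta+c|t|$ for $|t|\le2T$.*
- *(b) $R(t)+F(t)+T|\omega(t)|\lesssim(C\varepsilon)^n$ for $|t|\ge(n+\frac14)T$ and integers $n\ge0$.*
- *(c) $\omega\gtrsim c$ on $[T/4,T]$, and $\omega\gtrsim c\,\varepsilon^{1.2n-0.2}$ on $[T/4,(n+0.6)T]$ for integers $n\ge1$.*

*Proof.* *Existence.* We use a normalized iteration, similar to those in [4, 9]. Let $\mathcal K$ consist of all even, nonnegative, unimodal, $2$-Lipschitz functions $P$ with

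$$P(0)=\alpha,\qquad P(x)\le\tfrac34e^{1/2-|x|}\quad\text{for }|x|\ge\tfrac12 .$$

This set is convex and compact in $C_0(\mathbb R)$. It contains $\alpha\Lambda$, where $\Lambda(x)=(1-|x|)_+$. Put

$$\mathcal TP=\frac\alpha\sigma\,\Lambda*f(P),\qquad\sigma=(\Lambda*f(P))(0),\qquad\mu=\int_{-1/2}^{1/2}f(P)\,dx .$$

The Lipschitz bound gives $\mu\ge\Phi(\alpha)$. Unimodality gives $\sigma\ge\frac34\mu$ and $|(\Lambda*f(P))'|\le\mu$. Hence $\mathcal TP$ is $2$-Lipschitz, and it is also even and unimodal.

The contribution of $[-\frac12,\frac12]$ to $\Lambda*f(P)$ is convex for $x\ge\frac12$. It equals $\mu/2$ at $x=\frac12$ and vanishes for $x\ge\frac32$. The remaining contribution is $O(e^{-|x|})$. Therefore $\mathcal TP(x)\le(\frac23+C/\mu)e^{1/2-|x|}$ for $|x|\ge\frac12$, so $\mathcal T$ maps $\mathcal K$ continuously into itself. Schauder's theorem provides a fixed point. Then $R(t)=P(t/T)$ with $T^2=\alpha/\sigma$ solves (2).

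*The tip.* Put $\beta=2\sqrt{\Phi(\alpha)}$, so that $T\lesssim1/\beta$. From (2) we get

$$\omega(t)=\int_{t-T}^tF-\int_t^{t+T}F=2\int_0^tF-\int_{T-t}^{T+t}F .\tag{5}$$

Thus $\ddot R=-2F+F_*$ with $F_*(t)=F(t+T)+F(t-T)$, and

$$\Phi(\alpha)=\tfrac14\dot R(t)^2+Q(t),\qquad Q(t):=\Phi(R(t))-\tfrac12\int_0^tF_*\dot R .\tag{6}$$

On $[0,T/2]$ the function $F_*$ is bounded, and $R(T/2)\le\frac34$. Hence $\omega\le\beta+o(1)$ on this interval, $\omega(T/2)=\beta+o(1)$, and $T\asymp1/\beta$.

On $[0,\delta/\beta]$ we have $1-R\le3\delta$ and so $F\gtrsim\beta^2/\delta$. By (5) it follows that $\omega\gtrsim\beta$ on $[\delta/\beta,T/2]$, which proves $1-R\asymp\delta+c|t|$. Formula (5) at $t=T/2$ gives $\int F=\beta+o(1)$. For each fixed $\eta>0$ the integral of $F$ over $|t|\ge\eta T$ is at most $C_\eta T$. Equation (2) at $t=0$ therefore gives $T\beta\to1$, and (a) follows.

*The tails.* For $t\ge T$ we have $R(t)\le\varepsilon F(t-T)$ and $\omega(t)\le TF(t-T)$. Since $1-R(T/4)\gtrsim1$, induction gives (b).

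The first part of (c) follows from (5). For $t\ge T$ we differentiate (2) and use $f'(R)\ge1$ to get

$$\omega(t)\ge\int(T-|t-s|)_+\,\omega(s)\,ds .$$

By induction, $\omega\gtrsim c\,(\varepsilon/C)^l$ on $[T/4,(1+0.99\,l)T]$. We take $l=\lceil(n-0.4)/0.99\rceil\le1+1.1(n-1)$ and obtain (c). ∎

### 2.2 Dependence on the parameters

We now compare two waves at a moment when particle $0$ is about halfway between its two collisions. Square brackets around a quantity denote the difference of its values for the two waves.

**Lemma 9 (a wave is determined by one bond).** *Let $(R_k,V_k)=U_\alpha[x]_k$ and $(\tilde R_k,\tilde V_k)=U_{\tilde\alpha}[\tilde x]_k$ be waves from Lemma 8. Assume $|\Phi(\tilde\alpha)/\Phi(\alpha)-1|\le0.01$ and $x,\tilde x\in[-0.55,-0.45]$. With $\Delta:=|[R_0]|+|[V_0-V_1]|$ we have $c\,|[Tx]|\lesssim\Delta$ and*

$$|[R_n]|+c\,|[V_{n+1}]|+|[R_{-1-n}]|+c\,|[V_{-1-n}]|\lesssim\Delta\,\varepsilon^{0.8n}\qquad(n\ge0).\tag{7}$$

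*The bounds for the sites $-1-n$ remain valid while both waves evolve for a time $2T$.*

*Proof.* Put $A=|[\Phi(\alpha)]|/c^2\asymp|[\alpha]|/\delta$. By Lemma 8, $T$ and $\tilde T$ differ by less than one percent.

*Profiles.* Let $B=\|[F]\|_{L^1}$. Equation (2) at $t=0$ gives $c|[T]|\lesssim A+TB$. For general $t$ it then gives

$$\|[R]\|_\infty+c\,\|[R]\|_{L^1}\lesssim A+TB .$$

On $|t|\le0.6T$ the difference $[R]$ solves an equation as in Lemma 7, with $b=[F_*]$ and

$$\int|b|\lesssim\|[R]\|_{L^1}+|[T]|\lesssim T(A+TB).$$

Outside this interval $|[F]|\lesssim|[R]|$. Hence $B\lesssim cA+T(A+TB)$, and so $B\lesssim cA$. This shows

$$c|[T]|+\|[R]\|_\infty+\sup_{|t|\le0.6T}\big(T|[\dot R]|+|[Q]|\big)\lesssim A.\tag{8}$$

*Tails.* Let $T_+=\max\{T,\tilde T\}$, and let $\beta_l$ be the supremum of $|[R]|$ over $|t|\ge(l+\frac14)T_+$. Equation (2) and Lemma 8(b) give $\beta_l\lesssim\varepsilon\big(A(C\varepsilon)^{l-1}+\beta_{l-1}\big)$. Thus $\beta_l\lesssim A(C\varepsilon)^l$ with a larger $C$.

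Put $s=Tx$ and $\tilde s=\tilde T\tilde x$. The quantities in (7) involve the profiles only at arguments of modulus at least $(l+\frac14)T_+$, where $l=\lfloor0.989n+0.19\rfloor\ge\frac89n$. Corresponding arguments for the two waves differ by at most $|[s]|+(n+1)|[T]|$. By Lemma 8(b), estimate (7) therefore holds with $A+c|[s]|$ in place of $\Delta$. At later times the arguments for the sites $-1-n$ only increase.

*Parameters.* We have $R_0=R(s)$ and $V_0-V_1=\dot R(s)$. Between $s$ and $\tilde s$ we know $\dot R\asymp c$ and $|\dot Q|\lesssim c$. Thus (8) gives $c|[s]|\lesssim\Delta+A$, while (6) gives $c^2A\lesssim c\Delta+A+c|[s]|$. We conclude $A+c|[s]|\lesssim\Delta$. ∎

*Proof of Theorem 2.* Fix one wave for each $\alpha$. Continuity follows from (8), the bound $B\lesssim cA$, and the uniform tail bounds. At $x=-\frac12$, formula (6) yields

$$H(\alpha)-2\Phi(\alpha)=V_0V_1-2Q(-T/2)+\sum_{k\ne0,1}\tfrac12V_k^2+\sum_k\Phi(R_k).$$

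The right-hand side is $O(1)$ because $V_0\lesssim c$ and $V_1\lesssim T$. For $x=\tilde x=-\frac12$ we have $c|[s]|\lesssim A$. The preceding proof then gives (7) with $A$ in place of $\Delta$, and also $|[V_0]|\lesssim cA$. Hence

$$\big|[H]-2[\Phi(\alpha)]\big|\lesssim A=|[\Phi(\alpha)]|/c^2,$$

so $H$ is strictly increasing. ∎

## 3 The front of a general solution

From now on we use a small parameter $\theta\le\frac14$ and a large parameter $K$. We fix $\theta$ in §4.3 in terms of $\Phi$, and all statements hold for every $K\ge K_0(\Phi,\theta)$. The symbol $o(1)$ now refers to $K\to\infty$ with $\theta$ fixed, uniformly in the solution. Constants depend on $\theta$ only where we write $C_\theta$.

### 3.1 Removing known waves

**Definition 10 (decomposition of order $N$).** This is a splitting $u=\hat u+Z$ for large $t$, together with a Lipschitz function $Y$ with $\dot Y\ge2K$, that has the following properties.

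- **(D1)** $\|Z-\sum_{i=1}^NU_{\alpha_i}[x_i]\|\to0$, where the $x_i$ are Lipschitz, $\dot x_i\to c(\alpha_i)\ge2K$, $x_i-x_{i+1}\to\infty$, and $x_N=Y$. For $N=0$ we require only $Z=0$.
- **(D2)** $\|\hat u\|_{k\ge Y-n}\to0$ for every $n$.
- **(D3)** $\hat u=(\hat r,\hat v)$ solves (1) up to forcing terms $h_k\in\mathbb R^2$, and $\bar h^2:=\sum_ke^{|k-Y|}|h_k|^2$ is integrable in time.
- **(D4)** For some $0<\gamma<1$ we have $|Z_k|\le M\gamma^{Y-k}$ for $k\le Y$, and $\sum_{k\le Y}\gamma^{2(Y-k)}\hat r_k^2$ is integrable in time.

We write $H_*=\sum_iH(\alpha_i)$. Conditions (D1) and (D2) imply $H_*\le E$.

Let $\zeta(x)=1/(1+e^{-x})$, so that $\zeta'(x)\asymp e^{-|x|}$. We use the local energy balance

$$\frac{d}{dt}e(u_k)=f(r_{k-1})v_k-f(r_k)v_{k+1}.$$

Every solution has a decomposition of order $0$. Indeed, $f^2\le M\Phi$ on $(-\infty,r_{\max}]$. For large $c_0$ the sum $\sum_k\zeta(k-y-c_0t/2)\,e(u_k)$ is therefore nonincreasing in $t$ for each $y$. Choosing $y=c_0t/4$ proves (D2) for $\hat u=u$ and $Y=c_0t$. Condition (D3) holds with $h=0$. Condition (D4) serves only to estimate $Z$, and we do not impose it when $N=0$.

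For the rest of §3 and §4 we fix a solution and a decomposition of order $N$.

**Lemma 11 (weighted energy).** *Let $(z_k)_{k\ge J}\in\ell^2$ with $|z_k|\le\frac12$ solve (1) with forcing $h_k+(0,b_k)$, where the force of bond $J-1$ is omitted. Let $\dot X=K/2$ and $\psi\in\{\zeta,1+\zeta\}$. Then*

$$\mathcal E:=\sum_{k\ge J}\psi(k-X)\big(1+\zeta(k-Y)\big)e(z_k)$$

*satisfies*

$$\dot{\mathcal E}\le-\frac KC\sum_{k\ge J}e^{-|k-X|}|z_k|^2+C\sum_{k\ge J}\psi(k-X)|b_k||z_k|+C\bar h^2 .$$

*Proof.* Put $\mu_k=e^{-|k-X|}+\psi(k-X)e^{-|k-Y|}$, and note that $\mu_k\asymp\mu_{k-1}$. The time derivative of the $k$-th weight is at most $-K\mu_k/C$. Neighboring weights differ by $O(\mu_k)$, so after summation by parts the fluxes contribute $O(\sum\mu_k|z_k|^2)$. The forcing $h$ contributes $O(\sum\mu_k|z_k|^2+\bar h^2)$. Since $e(z_k)\asymp|z_k|^2$ and $K$ is large, the claim follows. ∎

### 3.2 Estimates ahead of and behind the front

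There is a constant $M_0\ge1$ such that, for all large $t$,

$$|v_k|+|\dot r_k|\le M_0,\qquad|r_k|\le M_0\big(1+(Y-k)_+\big).\tag{9}$$

The first bound follows from energy conservation. The second follows by integration, because $\dot Y\ge1$ and because $r_k$ is bounded for $k\ge Y$ by (D1) and (D2).

We choose first an integer $n_0\ge M_0+5$ and then a time $t_0$, both so large that for $t\ge t_0$

$$\|Z\|^2_{k\le Y-n_0}+\|\hat u\|^2_{k\ge Y-6n_0}+\int_{t_0}^\infty\bar h^2\le\frac1K,\qquad\Big|\sum_{k>Y-n_0}e(u_k)-H_*\Big|\le1 .\tag{10}$$

One further lower bound on $t_0$ is imposed in Lemma 17. We relabel the sites so that $2n_0\le Y(t_0)<2n_0+1$, and define

$$t_j:=\min\big\{t\ge t_{j-1}:\ r_j(t)\ge\tfrac12\ \text{ or }\ t=t_{j-1}+1/K\big\}\qquad(j\ge1).$$

We write $I_j=[t_j,t_{j+1}]$ and $\lambda_j=v_j(t_j)$. We call $t_j$ a *hitting time* if $r_j(t_j)=\frac12$. These times mark a front that moves with speed $K$ unless the solution pushes it faster.

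**Lemma 12 (the chain ahead stays quiet).**

- *(a) On $I_j$ we have $r_{j+1}\le\frac12$ and $\|\hat u\|^2_{k\ge j+2}+\|Z\|^2_{k\le j+n_0}\lesssim1/K$.*
- *(b) For $j\ge1$ we have $\sum_{k>j}e(u_k(t_j))=H_*+O(1)$.*
- *(c) We have $t_j\to\infty$, and $\limsup_{j\to\infty}\sup_{I_j}\|\hat u\|^2_{k\ge j+2+n}\lesssim e^{-n}$ for every $n\ge0$.*

*Proof.* We first show $Y(t_j)\ge j+2n_0$ by induction. If $t_j=t_{j-1}+1/K$, this follows from $\dot Y\ge2K$. Otherwise $r_j(t_j)\ge\frac12$ while $Z_j(t_j)$ is small, so (10) forces $j<Y(t_j)-6n_0$. This proves the bound for $Z$ in (a).

Fix $\bar t\in I_j$ and $n\ge0$. Assume for the moment that $\|\hat u\|_{k\ge l+2}\le\frac14$ on each $I_l$, up to time $\bar t$. Then $r_{l+1}(t_l)<\frac12$, and hence $r_{l+1}\le\frac12$ on $I_l$.

On $I_l$ we apply Lemma 11 to $\hat u$, with $J=l+2$, $\psi=\zeta$ and $X(t)=j+n-K(\bar t-t)/2$. The only nonzero term $b_k$ is $b_J=f(\hat r_{l+1})=O(1)$. Since $\bar t-t\le(j+1-l)/K$, its weight satisfies $\zeta(J-X)\lesssim e^{-n-(j-l)/2}$. Dropping a site at the end of $I_l$ decreases $\mathcal E$. Summing over $i\le l\le j$ gives

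$$\|\hat u(\bar t)\|^2_{k\ge j+2+n}\lesssim\frac{e^{-n}}K+\int_{t_i}^\infty\bar h^2+\sum_{k\ge i+2}\zeta\Big(k-\frac{i+j-1}2\Big)|\hat u_k(t_i)|^2.\tag{11}$$

For $i=n=0$ the right-hand side is $O(1/K)$. A continuity argument now removes the provisional assumption and proves (a). Statement (b) follows from (a) on $I_{j-1}$ and from (10).

By (a) and (9), the lengths of the intervals $I_j$ are bounded below, so $t_j\to\infty$. To finish (c), let first $j\to\infty$ and then $i\to\infty$ in (11). ∎

The next estimate is the reason why $c_*$ is independent of the energy.

**Lemma 13 (polynomial bounds behind the front).** *For $j\ge1$, $t\in I_j$ and $n\ge0$ we have*

$$|r_{j-n}(t)|+(t_{j+2}-t)\,|v_{j-n}(t)|\lesssim(n+1)^3 .$$

*Proof.* Put $k=j-n$ and $s=t_{\max\{k-1,0\}}$. Then $t_{j+2}-s\le n+3$.

*Large $n$.* Let $n>M_0$. Then $|v_k|\le n$. If $k\ge-2n_0$, we have $|r_k(s)|\le1$ by Lemma 12 or (10). Otherwise $n>2n_0$, and (9) gives $|r_k(s)|\le M_0(2+2n)$. In both cases $|r_k(t)|\lesssim M_0n\le n^2$.

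*Small $n$.* Let $-1\le n\le M_0$ and $J=j+3$. Consider the positive quantity

$$S_k=\sum_{l=k}^{J-1}(l-k+1)(1-r_l),\qquad\text{for which}\qquad\dot S_k=(J-k)v_J-\sum_{l=k}^{J-1}v_l .$$

At time $s$ the states $u_k,\dots,u_J$ are small. Hence $S_k(s)\le C(n+2)^2$ and $\dot S_k(s)\le C(n+2)$. By Lemma 12, the quantities $f(r_{J-1})$, $f(r_J)$ and $v_J$ are $O(1)$ on $[s,t_{j+2}]$. Since $f\ge-C$, we get

$$\ddot S_k=(J-k)\dot v_J-f(r_{k-1})+f(r_{J-1})\le C(n+2).$$

It follows that $S_k\le C(n+2)^3$ and $\dot S_k\le C(n+2)^2$ on this interval. Taylor's formula and $S_k(t_{j+2})>0$ give the opposite bound

$$(t_{j+2}-t)\dot S_k(t)\ge-C(n+2)^3 .$$

The claim follows from $0<1-r_k\le S_k$ and $v_k=v_J-\dot S_k+\dot S_{k+1}$. ∎

### 3.3 A single collision

We call step $j\ge1$ *fast* if $t_j$ is a hitting time and $\lambda_j\ge3K$. A fast step is *regular* if $\lambda_{j+1}\le\lambda_j+1$, and *irregular* otherwise.

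**Lemma 14 (transfer of velocity).** *If step $j$ is fast, then $t_{j+1}$ is a hitting time and*

$$\lambda_{j+1}\ge\lambda_j-CK^{-1/2}.\tag{12}$$

*If the step is regular, there are times $t_j<\tau_j<s_j<t_{j+1}$ with $\dot r_j(\tau_j)=0$ and the following properties. Here $c,T,\delta$ belong to the wave with amplitude $\alpha_j:=r_j(\tau_j)$.*

- *(a) $c=(1+o(1))\lambda_j$ and $s_j-\tau_j=o(T)$. Both $\tau_j-t_j$ and $t_{j+1}-\tau_j$ equal $(\frac12+o(1))T$.*
- *(b) $\frac12\le r_j(t)\le1-(\delta+c|t-\tau_j|)/C_\theta$ on $[t_j,s_j]$.*
- *(c) The impulses satisfy*
$$\int_{t_j}^{s_j}|f(r_{j-1})|\le C_\theta,\qquad\int_{\tau_j}^{s_j}f(r_j)=\big(\tfrac12-\theta+o(1)\big)c,\qquad\int_{s_j}^{t_{j+1}}|f(r_j)|\lesssim\theta c .$$

*Proof.* Write $\lambda=\lambda_j$. Let $g=f+C$ with $C$ so large that $g\ge1$, and define

$$p(t)=\int_{t_j}^tg(r_{j-1}),\qquad y(t)=\int_{t_j}^tg(r_j),\qquad\Psi(r)=\int_{1/2}^rg .$$

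Both $p$ and $y$ increase, and $v_j=\lambda+p-y$. By Lemma 12 there is $\kappa=CK^{-1/2}$ that bounds $|v_{j+1}-y|$ and $|v_{j+2}|$ on $I_j$, as well as $|r_{j+1}(t_j)|$. Using $y$ as the independent variable we have $d\Psi(r_j)/dy=\dot r_j$, and therefore

$$\Big|\Psi(r_j)-y(\lambda-y)-\int_0^yp\,dy\Big|\le\kappa y .\tag{13}$$

*Three phases.* While $y\le\kappa$ we have $\dot r_j\ge\lambda-3\kappa$. Since $r_j<1$, this first phase lasts at most $(\frac12+o(1))/\lambda$.

While $\kappa\le y\le\lambda-2\kappa$, estimate (13) gives $\Psi(r_j)\ge y(\lambda-\kappa-y)\ge\kappa\lambda/2$. Since $\dot y=g(r_j)\gtrsim\Psi(r_j)^{1+1/m}$, this second phase lasts at most

$$C\int_\kappa^{\lambda-2\kappa}\big(y(\lambda-\kappa-y)\big)^{-1-1/m}dy\lesssim\lambda^{-1}(\kappa\lambda)^{-1/m}=o(1/\lambda).$$

During both phases $r_{j+1}=o(1)$, so they are completed before $t_{j+1}$.

In the remaining third phase $v_{j+1}\ge\lambda-3\kappa$. Hence $r_{j+1}$ reaches $\frac12$ within a further time $(\frac12+o(1))/\lambda$. The total time is less than $1/K$, so $t_{j+1}$ is a hitting time and (12) holds.

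*Regular steps.* Now $y\le\lambda+1+\kappa$ on $I_j$. The third phase therefore lasts $(\frac12+o(1))/\lambda$, and $y$ grows by at most $2$ during it. At some moment of this phase we thus have $\Psi(r_j)\le g(r_j)\lesssim\lambda$. Then (13) implies

$$\int_0^{\lambda-2\kappa}p\,dy\lesssim\lambda .$$

Define $s_j$ by $y(s_j)=(1-\theta)\lambda$. Since $p$ is increasing, we find on $[t_j,s_j]$ that

$$p\lesssim1/\theta,\qquad\dot r_j=\lambda-2y+O(1/\theta),\qquad0\le\Psi(r_j)=y(\lambda-y)+O(\lambda).$$

So $\dot r_j$ has a first zero $\tau_j<s_j$. There $y=\lambda/2+O(1/\theta)$ and $\Phi(\alpha_j)=(\frac14+o(1))\lambda^2$. Both $\tau_j$ and $s_j$ lie in the second phase, and the first phase ends with $r_j=1-o(1)$. Together with Lemma 8 this proves (a) and (c).

On $[t_j,s_j]$ we have $0\le\Psi(r_j)\lesssim\lambda^2$, so $r_j\ge\frac12$ and $1-r_j\gtrsim\delta$. For $y\le\lambda/4$ we have $\dot r_j\ge\lambda/3$. For $\lambda/4\le y\le(1-\theta)\lambda$ we have $\Psi(r_j)\gtrsim\theta\lambda^2$, so this range is crossed within a time $C_\theta\delta/\lambda$. These facts give (b). ∎

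The losses permitted by (12) could still add up over infinitely many collisions. The next section shows that they do not.

## 4 Main result on fast fronts

### 4.1 Comparison with a solitary wave

In a regular step $j$ we compare $u$ with the exact wave

$$U^j(t)=U_{\alpha_j}\big[j+c(\alpha_j)(t-\tau_j)\big].$$

Its $j$-th bond has the same value and the same derivative as $r_j$ at time $\tau_j$. On $I_j$ we write $U^j_k=(R_k,V_k)$ and

$$w_k=(\rho_k,\nu_k)=u_k-U^j_k,\qquad\phi_k=f(r_k)-f(R_k),\qquad\Gamma_k=\Gamma(r_k,R_k),\qquad\omega_k=-\dot R_k .$$

We introduce a *gain* $G_j$, a *deviation* $D_j$, and the size $a_j$ of the disturbance that the front meets:

$$G_j=\sum_{k<j}\int_{I_j}\omega_k\Gamma_k+\int_{\tau_j}^{t_{j+1}}\omega_j\Gamma_j ,$$

$$D_j=\sup_{I_j}\big(|w_{j+1}|+|\nu_{j+2}|\big)+\sup_{[t_j,\tau_j]}|w_j|+\int_{t_j}^{\tau_j}|\phi_{j-1}|+\int_{I_j}|\phi_j| ,$$

$$a_j^2=|w_{j+1}(t_j)|^2+|w_{j+2}(t_j)|^2+\int_{I_j}\rho_{j+2}^2 .$$

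All integrands in $G_j$ are nonnegative, by unimodality and Lemma 6.

**Lemma 15 (the gain controls the deviation).** *In a regular step we have*

$$D_j^2\lesssim a_j^2+\theta G_j\qquad\text{and}\qquad|w_j(t_j)|+|w_{j+1}(t_j)|\le C_\theta .$$

*Proof.* For $k=j+1,j+2$ both $r_k$ and $R_k$ stay away from $1$ on $I_j$, so $|\phi_k|\lesssim\min\{|\rho_k|,1\}$. Put

$$\Pi_-=\int_{t_j}^{s_j}|\phi_{j-1}|\le C_\theta,\qquad\Pi_+=\int_{s_j}^{t_{j+1}}|\phi_j| .$$

*The collision.* We have $\ddot\rho_j=-2\phi_j+\phi_{j-1}+\phi_{j+1}$ and $\rho_j(\tau_j)=\dot\rho_j(\tau_j)=0$. By Lemmas 8(a) and 14(b) we may apply Lemma 7, which gives

$$\sup_{[t_j,s_j]}|\dot\rho_j|+\int_{t_j}^{s_j}|\phi_j|\le C_\theta\Big(\Pi_-+\int_{I_j}|\phi_{j+1}|\Big)\le C_\theta .\tag{14}$$

Since $w_{j+1}(t_j)$ is small and $\nu_j=\dot\rho_j+\nu_{j+1}$, the second claim follows.

Combining (14) with Lemmas 14(c) and 8(a), we get

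$$\int_0^{s_j-\tau_j}F=\big(\tfrac12-\theta+o(1)\big)c,\qquad\int_{s_j-\tau_j}^\infty F=(\theta+o(1))c .$$

By (5), this implies $\omega_{j-1}\gtrsim\theta c$ on $[t_j,s_j]$ and $\omega_j\gtrsim c$ on $[s_j,t_{j+1}]$. With Lemma 14(c) it also implies

$$\Pi_++\int_{s_j}^{t_{j+1}}(1-R_j)^{-m-1}\lesssim\theta c .$$

*The impulses from behind.* Estimate (4) now yields

$$\Pi_-^2\le C_\theta\,G_j/c=o(1)\,G_j,\qquad\Pi_+^2\lesssim\theta c\cdot G_j/c=\theta G_j .$$

Inserting this into (14), we obtain

$$\Pi_-+\sup_{[t_j,s_j]}|\dot\rho_j|+\int_{I_j}|\phi_j|\lesssim\sqrt{\theta G_j}+o(1)\sup_{I_j}|\rho_{j+1}| .$$

Finally we integrate

$$\dot\nu_{j+1}=\phi_j-\phi_{j+1},\qquad\dot\nu_{j+2}=\phi_{j+1}-\phi_{j+2},\qquad\dot\rho_{j+1}=\nu_{j+1}-\nu_{j+2}$$

over the short interval $I_j$. This gives $D_j\lesssim a_j+\sqrt{\theta G_j}+o(1)D_j$. ∎

Suppose that the steps $j$ and $j+1$ are both regular. By Lemma 14, we can apply Lemma 9 to $U^j$ and $U^{j+1}$ at time $t_{j+1}$, with site $j+1$ in the role of site $0$. We call the corresponding mismatch $\Delta_j$. Comparing both waves with $u(t_{j+1})$ shows that

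$$\Delta_j\lesssim D_j+\min\{D_{j+1},C_\theta\}.\tag{15}$$

### 4.2 The energy of the front

The relative energy of site $k$ is

$$e(u_k|U_k)=\tfrac12\nu_k^2+\Phi(r_k)-\Phi(R_k)-f(R_k)\rho_k .$$

Since $u$ and $U^j$ both solve (1), a direct computation gives

$$\frac d{dt}e(u_k|U^j_k)=\phi_{k-1}\nu_k-\phi_k\nu_{k+1}-\omega_k\Gamma_k .\tag{16}$$

For a regular step we define

$$L_j:=E-\sum_{k<j}e(u_k|U^j_k)\Big|_{t=t_j}.$$

Equivalently, with all terms evaluated at $t_j$,

$$L_j=\sum_{k<j}\big(e(U_k^j)+V_k\nu_k+f(R_k)\rho_k\big)+\sum_{k\ge j}e(u_k).\tag{17}$$

By Lemma 8(b), the quantities $f(R_k)$ and $cV_k$ decay geometrically behind the front. By Lemma 13, $\rho_k$ and $T\nu_k$ grow at most polynomially. So the first sum in (17) is $O(1)$, and Lemma 12(b) gives

$$L_j=\tfrac12\lambda_j^2+H_*+O(1).\tag{18}$$

**Lemma 16 (almost monotonicity).** *If the steps $j$ and $j+1$ are regular, then*

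$$L_{j+1}-L_j\ge\tfrac12G_j-C(D_j^2+\Delta_j^2).\tag{19}$$

*Moreover, the deviation from $U^j$ at time $t_{j+1}$ satisfies*

$$|\rho_{j-n}|+T|\nu_{j-n}|\lesssim\varepsilon^{-0.65n}\big(\sqrt{G_j}+D_j\big)\qquad(n\ge0).\tag{20}$$

*Proof.* *The deviation behind the front.* Let $\mathcal J=[t_{j+1}-T/10,\,t_{j+1}]$, and put

$$\bar\Gamma_n=\int_{\mathcal J}\Gamma_{j-n},\qquad\Pi_n=\int_{\mathcal J}|\phi_{j-n}| .$$

On $\mathcal J$, the profile $R_{j-n}$ is evaluated at arguments in $[(n+0.3)T,(n+0.6)T]$. Lemma 8(c) and $T=\varepsilon c$ therefore give

$$c\,\bar\Gamma_n+T\,\bar\Gamma_{n+1}\lesssim\varepsilon^{-1.2n}G_j .\tag{21}$$

Since $t_{j+2}-t_{j+1}\asymp T$, Lemma 13 gives $|r_{j-n}|+T|v_{j-n}|\lesssim(n+1)^3$ on $\mathcal J$. The momentum balance

$$f(r_{j-n})=f(r_{j+1})+\frac d{dt}\sum_{l=j-n+1}^{j+1}v_l$$

and the bound $f\ge-C$ then show that $\Pi_n\lesssim c\,(n+1)^4$. By (3) and (4) we conclude

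$$c\int_{\mathcal J}\rho_{j-n}^2\lesssim(n+1)^3c\,\bar\Gamma_n,\qquad(T\Pi_n)^2\lesssim(n+1)^4\,T\,\bar\Gamma_n .$$

Every $C^2$-function on $\mathcal J$ satisfies

$$\sup\big(|\rho|+T|\dot\rho|\big)\lesssim c\int_{\mathcal J}|\rho|+T\int_{\mathcal J}|\ddot\rho| .$$

We apply this to $\rho_{j-n}$, using $\ddot\rho_k=\phi_{k-1}-2\phi_k+\phi_{k+1}$, the bound $|\phi_{j+1}|\lesssim D_j$, and (21). The result is

$$|\rho_{j-n}|+T|\dot\rho_{j-n}|\lesssim(n+1)^2\varepsilon^{-0.6n}\big(\sqrt{G_j}+D_j\big).$$

Since $\nu_{j-n}=\nu_{j+1}+\sum_{l=0}^n\dot\rho_{j-l}$, this proves (20).

*The balance on $I_j$.* We sum (16) over $k<j$ on $[t_j,\tau_j]$ and over $k\le j$ on $[\tau_j,t_{j+1}]$. The series converge because $w$ is a $C^1$-curve in $\ell^2$. Since $\rho_j(\tau_j)=0$, we find

$$E-\sum_{k\le j}e(u_k|U^j_k)\Big|_{t_{j+1}}-L_j=G_j+\int_{t_j}^{\tau_j}\phi_{j-1}\nu_j+\int_{\tau_j}^{t_{j+1}}\phi_j\nu_{j+1}-\tfrac12\nu_j(\tau_j)^2\ge G_j-CD_j^2 .$$

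*The change of the comparison wave.* At time $t_{j+1}$ we replace $U^j$ by $U^{j+1}$. For $k\le j$ this changes the relative energy by

$$O\big(|[V_k]|\,|\nu_k|+|[R_k]|\,|\rho_k|+|[V_k]|^2+|[R_k]|^2\big).$$

By (7) and (20), the sum of these changes is $O\big(\Delta_j(\sqrt{G_j}+D_j+\Delta_j)\big)$. Young's inequality completes the proof of (19). ∎

It remains to sum the disturbances that the front meets on its way.

**Lemma 17 (square summability of the disturbances).** *If $t_0$ is sufficiently large and the steps $j_1,\dots,j_2$ are regular, then*

$$\sum_{j=j_1}^{j_2}a_j^2\lesssim1+o(1)\sum_{j=j_1}^{j_2}D_j^2 .$$

*Proof.* *The tails of the known waves.* Let $\eta_j=\sup_{I_j}\sup_{k\le j+2}|Z_k|$. This vanishes if $N=0$. Otherwise (D4) gives $\eta_j\le M\gamma^{Y(t_j)-j}$. In a regular step we have $\hat r_j\ge\frac14$ on $[t_j,\tau_j]$, and $\tau_j-t_j\gtrsim1/M_0$. Since $Y$ is Lipschitz,

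$$\eta_j^2\le M\int_{I_j}\gamma^{2(Y-j)}\hat r_j^2$$

with $M$ independent of $t_0$. By (D4) we can choose $t_0$ so large that the sum of $\eta_j^2$ over all regular steps is at most $1$.

*Between the hitting times.* On $I_j$ we apply Lemma 11 to $z=\hat u-U^j$, with $J=j+2$, $\psi=1+\zeta$ and $X=j+K(t-t_j)/2$. For $k\ge j+2$ the state $z_k$ is small, $R_k\lesssim e^{j-k}$, and

$$f(\hat r_k)-f(R_k)=f(\hat r_k-R_k)+O(R_k|z_k|).$$

The boundary force $f(\hat r_{j+1})-f(R_{j+1})$ is $O(D_j+\eta_j)$. As $K$ is large, we obtain

$$\dot{\mathcal E}\le-|z_{j+2}|^2+C\big(D_j^2+\eta_j^2+\bar h^2\big)\qquad\text{on }I_j .\tag{22}$$

*At the hitting times.* At $t_{j+1}$, for $j<j_2$, the function $X$ jumps up by at least $\frac12$. This decreases $\mathcal E$ by at least $B_j^2/C$, where

$$B_j^2:=\sum_{k\ge j+2}e^{j-k}|z_k(t_{j+1}-)|^2 .$$

Dropping site $j+2$ decreases $\mathcal E$ further. By (7), passing to $U^{j+1}$ changes $z_k$ by $o(1)\Delta_je^{j-k}$ for $k\ge j+2$. This increases $\mathcal E$ by at most $o(1)(B_j^2+\Delta_j^2)$.

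We add up these estimates, using $\mathcal E(t_{j_1})\lesssim1$, $|I_j|\le1/K$ and (15). The result is

$$\sum_{j=j_1}^{j_2}\int_{I_j}|z_{j+2}|^2+\sum_{j=j_1}^{j_2-1}B_j^2\lesssim1+o(1)\sum_{j=j_1}^{j_2}D_j^2 .\tag{23}$$

Finally, $a_{j_1}\lesssim1$. For $j>j_1$ the identity $w=z+Z$ gives

$$a_j^2\lesssim B_{j-1}^2+o(1)\Delta_{j-1}^2+\eta_j^2+\int_{I_j}|z_{j+2}|^2,$$

and the claim follows from (23). ∎

### 4.3 Convergence to a solitary wave

**Theorem 18 (fast fronts become solitary waves).** *Suppose that $t_i$ is a hitting time with $\lambda_i\ge4K$. Then $u$ has a decomposition of order $N+1$, and the additional wave satisfies*

$$H(\alpha_{N+1})\ge\tfrac12\lambda_i^2-C\lambda_iK^{-1/2}.$$

*Proof.* *Runs of regular steps.* Let the steps $j_1,\dots,j_2$ be regular. In the next two formulas all sums run over $j_1\le j<j_2$. Lemmas 15 and 17 give

$$\sum D_j^2\lesssim1+\theta\sum G_j .\tag{24}$$

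We sum (19) and use (15), taking the bound $C_\theta$ in the last term. This yields

$$L_{j_2}-L_{j_1}\ge\big(\tfrac12-C\theta\big)\sum G_j-C_\theta\ge\tfrac14\sum G_j-C_\theta ,\tag{25}$$

where we now fix $\theta$ small enough. By (18) and (12), it follows that

$$\lambda_{j_2+1}\ge\lambda_{j_1}-CK^{-1/2},$$

regardless of the length of the run.

*Persistence.* An irregular step increases $\lambda_j$ by more than $1$. A run of regular steps followed by an irregular one therefore increases it by at least $\frac12$. By induction, all steps $j\ge i$ are fast and

$$\lambda_j\ge\lambda_i-CK^{-1/2}+\tfrac12\,\#\{\text{irregular steps in }[i,j)\}.\tag{26}$$

Since $\lambda_j\le M_0$, all steps are regular from some index on. Now (18), (25), (24) and (23) show that $G_j$, $D_j^2$ and $B_j^2$ are summable. By (19), the bounded sequence $L_j$ converges.

*Local convergence.* Let $\varepsilon_j$ belong to $\alpha_j$. These numbers are bounded below, and consecutive ones differ by a factor $1+o(1)$. The sequence $\xi_j:=\sqrt{G_{j-1}}+D_{j-1}+D_j$ is square summable. We claim that

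$$\sup_{I_j}|u_{j-n}-U^j_{j-n}|\le M\xi_j\,\varepsilon_{j-1}^{-0.65n}\qquad(n\ge-1).\tag{27}$$

At time $t_j$ this follows from (20), (7) and the definition of $D_j$. On $I_j$ we have $|w_{j+1}|\le D_j$ and $|\dot w_k|\le M\sum_{|l-k|\le1}|w_l|$. Gronwall's lemma in the weighted supremum norm gives (27).

Ahead of the front, $B_j\to0$ and Lemma 12(c) imply $\|z(t_{j+1}-)\|_{k\ge j+2}\to0$. By (7) and (22), it follows that $\sup_{I_j}\|z\|_{k\ge j+2}\to0$. Moreover, $\hat r_j(t_j)\ge\frac14$ and (D2) force $Y(t_j)-j\to\infty$. Altogether,

$$\sup_{I_j}\|u-Z-U^j\|_{k\ge j-n}\to0\qquad\text{for every }n .\tag{28}$$

*Convergence of the parameters.* We insert (27), (28) and (D1) into (17) and get $L_j-H(\alpha_j)\to H_*$. Hence $H(\alpha_j)$ converges. Since $H$ is strictly increasing and $\alpha_j\le r_{\max}$, the amplitudes converge to some $\alpha=:\alpha_{N+1}<1$. The lower bound for $H(\alpha)$ follows from (18) and (26). We also have $c(\alpha)\ge3K$ by Lemma 14(a).

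Let $x=x_{N+1}$ be piecewise linear with $x(\tau_j)=j$. Lemma 9 gives $|\tau_{j+1}-\tau_j-1/c(\alpha_j)|\lesssim\Delta_j\to0$. Therefore

$$\dot x\to c(\alpha),\qquad Y-x\to\infty,\qquad\sup_{I_j}\|U^j-U_\alpha[x]\|\to0 .\tag{29}$$

*The new decomposition.* On $I_j$ we put

$$W=(1-s)U^{j-1}+sU^j,\qquad s=\frac{t-t_j}{t_{j+1}-t_j},$$

which defines a continuous function of time. Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, $\chi=0$ on $(-\infty,5]$ and $\chi=1$ on $[6,\infty)$. With $\varepsilon=c(\alpha)^{-2}$ we set

$$\hat u^{\rm new}_k=\chi(x-k)(u_k-W_k),\qquad Z^{\rm new}=u-\hat u^{\rm new},\qquad Y^{\rm new}=x,\qquad\gamma^{\rm new}=\varepsilon^{0.75}.$$

For large $j$, $t\in I_j$ and $n\ge1$, Lemma 8(b), Lemma 9 and (27) give

$$|W_{j-n}|\le M\varepsilon^{0.75n},\qquad|U^j_{j-n}-U^{j-1}_{j-n}|\le M\xi_j\varepsilon^{0.75n},\qquad|u_{j-n}-W_{j-n}|\le M\xi_j\varepsilon^{-0.7n}.$$

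Since $|x-j|\le1$ on $I_j$, these bounds imply (D2) and (D4). Condition (D1) follows from (28) and (29), because $Z^{\rm new}=W$ for $k\le x-6$.

The forcing in the equation for $\hat u^{\rm new}$ vanishes for $k\ge x-4$. Elsewhere it has three sources.

- The cutoff contributes at most $M\xi_j$, at a bounded number of sites near $x$.
- The interpolation in $W$ contributes at most $M\xi_j\varepsilon^{0.75n}$ at site $j-n$.
- The nonlinearity contributes terms $f(R+\rho)-f(R)-f(\rho)$, where $R$ and $\rho$ are the first components of $W_k$ and $u_k-W_k$. At site $j-n$ these are bounded by $MR|\rho|\le M\xi_j\varepsilon^{0.05n}$.

Since $e\,\varepsilon^{0.1}<1$ for large $K$, the new forcing satisfies $\bar h^2\le M\xi_j^2$ on $I_j$. This proves (D3). ∎

## 5 Proof of the resolution results

*Proof of Theorem 3.* Fix $K=K_0$ and put $c_*=18K$. We start from a decomposition of order $0$ and apply Theorem 18 as long as possible. Each wave has energy at least $K^2$, and $H_*\le E$. After finitely many applications we therefore reach a decomposition for which $\lambda_j<4K$ at every hitting time.

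Let $t_j$ be such a hitting time. On $I_{j-1}$ we have $\dot v_j\ge-C$, and hence $v_j\le4K+1$. Moreover, $|v_{j+1}|\le1$ on this interval, and $r_j$ grows by at least $\frac14$. Thus $t_j-t_{j-1}\ge1/(17K)$. The same bound holds trivially if $t_j$ is not a hitting time.

It follows that $j\le17K(t-t_0)$ for $t\in I_j$. Lemma 12(c) now gives $\|\hat u(t)\|_{k\ge c_*t}\to0$, and this is unaffected by the relabeling of the sites. The theorem follows from (D1) once we discard the waves with speed less than $c_*$, which leave the region $k\ge c_*t$. ∎

*Proof of Theorem 4.* We take $K=\lambda/5$ and a decomposition of order $0$. We start the construction of §3.2 at $t_0=0$, without relabeling.

Since $Z=0$ and $h=0$, the proof of Lemma 12 needs only $\|u(0)\|^2_{k\ge2}\le1/K$ and $r_1(0)<\frac12$, and Lemma 17 imposes no condition on $t_0$. In Lemma 13 we enlarge $M_0$ so that $M_0\ge\|r(0)\|_\infty$, which settles the case of large $n$. For small $n$, the smallness of the rear sites was used only for the upper bounds on $S_k(s)$ and $\dot S_k(s)$. At $s=0$ these follow from $r_l(0),v_l(0)\ge-1$. So the results of §3 and §4 apply.

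On $I_0$ we have $v_1\ge\lambda-C/K$ and $|v_2|\le1$. Since $r_1(0)\ge-1$, the time $t_1$ is a hitting time, with $\lambda_1\ge\lambda-C/\lambda\ge4K$. Theorem 18 provides a wave with

$$H(\alpha)\ge\tfrac12\lambda^2-C\sqrt\lambda\qquad\text{and}\qquad\|u-U_\alpha[x]\|_{k\ge x-n}\to0\quad\text{for all }n .$$

For large $\lambda_*$ its speed exceeds $c_*$. As no energy remains ahead of it, it is the leading wave of Theorem 3. ∎

*Proof of Corollary 5.* We evaluate Theorem 3 at $t=n\tau$ and shift by $np$ sites. Since $p>c_*\tau$, the shifted regions exhaust $\mathbb Z$. Hence $\sum_iU_{\alpha_i}[x_i(n\tau)-np]$ converges pointwise to $u(0)$. The waves separate, so along a subsequence the limit is either zero or a single wave $U_\alpha[x_0]$. As $u\ne0$, we have $u(0)=U_\alpha[x_0]$, and uniqueness for (1) gives the claim. ∎
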